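\documentclass[runningheads,a4paper]{llncs}
\usepackage{a4wide}
\usepackage{algorithmic}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\mainmatter

\title{Hereditary Two-Coloring Made Polychromatic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Hereditary Two-Coloring Made Polychromatic}
\institute{}
\maketitle

\begin{abstract}
In 1972, Berge showed that if all induced sub-hypergraphs of a hypergraph are
two-colorable, then its vertices can be $k$-colored so that every hyperedge of
size at least $k$ contains all $k$ colors. A central conjecture in the theory of
cover-decomposition says that a statement of this kind survives when
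two-colorability is assumed only for hyperedges of size at least some constant
$h$. The conjecture was open already for three colors. We prove it, and obtain
the following results:

\begin{enumerate}
\item[(i)] Suppose that every induced sub-hypergraph of $H$ has a two-coloring
with no monochromatic hyperedge of size at least $h$. Then, for every
$k\geq 3$, there is a $k$-coloring of $H$ in which every hyperedge of size at
least $k^{O(\log\log k)}$ contains all $k$ colors. The implied constant depends
only on $h$. Hence every family of sets whose thick finite coverings split into
two coverings has the same property for any number of coverings.

\item[(ii)] The bound improves to $k^{O(1)}$ if, in addition, the hypergraph is
shrinkable or is induced by regions of linear union-complexity.

\item[(iii)] If all induced sub-hypergraphs of an $n$-vertex hypergraph have
bounded chromatic number, then it has a $k$-colorful coloring with $k^{O(1)}$
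colors and a $k$-Strong Conflict-Free coloring with $k^{O(1)}\log n$ colors.
\end{enumerate}

The main tool is a theorem showing that hereditary colorability by itself
forces a form of sparsity. Its proof uses entropy and martingales.\\

\noindent
\textbf{Key Words.} Polychromatic colorings, Cover-decomposition, Colorful
colorings, Conflict-Free colorings, Geometric hypergraphs.
\end{abstract}

\section{Introduction and Preliminaries}
\label{sec:intro}

Scheduling problems in wireless and sensor networks lead to several
strengthenings of hypergraph coloring. Let $H=(V,\E)$ be a finite hypergraph.
For $S\subseteq V$, the \emph{induced sub-hypergraph} $H[S]$ has vertex set $S$
and hyperedges $e\cap S$, $e\in\E$. The \emph{chromatic number} $\chi(H)$ is the
smallest number of colors that leaves no hyperedge of size at least two
monochromatic. A coloring is \emph{$k$-colorful} \cite{aloupis} if each
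hyperedge $e$ receives at least $\min\{|e|,k\}$ colors. It is \emph{$k$-Strong
Conflict-Free} if at least $\min\{|e|,k\}$ colors appear exactly once in each
$e$. The smallest numbers of colors in such colorings are denoted by $c_H(k)$
and $f_H(k)$, respectively.

Horev, Krakovski and Smorodinsky \cite[Theorem~1]{HKS} related these two
parameters. For $k\geq2$ and a hypergraph $H$ with $n\geq2$ vertices, they
proved that
\begin{equation}
\label{eq:HKS}
c_{H[S]}(k)\leq \ell \ \mbox{ for all } S\subseteq V
\quad\Longrightarrow\quad f_H(k-1)=O(\ell\log n).
\end{equation}
They applied this to the hypergraph $H(\R)$ of a finite family $\R$ of regions.
Its vertices are the regions, and each point defines the hyperedge of all
regions containing it. Suppose that $\R$ consists of simple closed Jordan
regions of \emph{linear union-complexity}, meaning that the boundary of the
union of any $t$ of them has $O(t)$ vertices. Then $c_{H(\R)}(k)=O(k)$
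\cite[Theorem~3]{HKS}.

The battery lifetime problem that motivates colorful colorings asks for more.
There the regions are sensor ranges, and the sensors are to work in $k$ shifts,
each of which covers all the targets. So only $k$ colors are available, and
every large hyperedge must contain all of them. Such a coloring is called
\emph{polychromatic}.

\begin{definition}
Let $m_H(k)$ be the least positive integer $m$ such that every induced
sub-hypergraph of $H$ has a $k$-coloring in which every hyperedge with at least
$m$ vertices contains all $k$ colors.
\end{definition}

For example, the hypergraph of discrete intervals of $\{1,\ldots,n\}$ has
$m_H(k)\leq k$, since any subset can be colored cyclically. Merging colors shows
that $m_H(k)$ is non-decreasing in $k$.

For $H=H(\R)$, bounding $m_H(k)$ is the \emph{cover-decomposition} problem of
Pach \cite{Pach80}. The passage from two colors to $k$ colors has been carried
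out separately for different geometric families. For translates of a centrally
symmetric convex polygon, the exponential bound of \cite{Pach86} was reduced to
a quadratic one \cite{PachToth} and then to a linear one \cite{aloupis2}. Gibson
and Varadarajan \cite{GV} extended the linear bound to all convex polygons. For
octants, Keszegh and P\'alv\"olgyi \cite{KPoct} settled the case of two colors,
and Cardinal et al.\ \cite{CKMU} obtained a polynomial bound for $k$ colors.
Keszegh and P\'alv\"olgyi \cite{KPself} showed that two colors yield a
polynomial bound for points with respect to self-coverable shapes.

It has been conjectured that no geometry is needed for this passage: \emph{if
$m_H(2)$ is bounded on a class of hypergraphs, then so is $m_H(k)$, for every
$k$} (see \cite{PPT,Pal}). Berge's theorem on balanced hypergraphs \cite{Berge}
gives $m_H(k)\leq k$ when $m_H(2)\leq2$. P\'alv\"olgyi \cite{Pal} found a
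hypergraph with $m_H(2)=3$ and $m_H(3)=6$, which refutes the natural guess
$m_H(k)\leq (k-1)(m_H(2)-1)+1$. To our knowledge, no upper bound on $m_H(3)$ in
terms of $m_H(2)$ was known beyond Berge's case.\\

\noindent\textbf{Remark.} The hypothesis has to include the induced
sub-hypergraphs. Take all $m$-subsets of a set of size $3m$, and add one common
new vertex to each of them. This hypergraph is two-colorable, but in every
three-coloring some hyperedge misses a color.

\paragraph{Our Contribution:}
We prove the conjecture, with a bound that is nearly polynomial in $k$.
Throughout, $\log$ is the binary logarithm and $[q]=\{1,\ldots,q\}$.

\begin{theorem}
\label{th:main}
For every integer $h\geq 2$ there is a constant $a$ such that every hypergraph
$H$ with $m_H(2)\leq h$ satisfies
$$
m_H(k)\leq k^{a\log\log k}\qquad\mbox{for all } k\geq 3 .
$$
\end{theorem}

In the language of coverings, this reads as follows.

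\begin{corollary}
\label{cor:cover}
Let $\F$ be any family of sets. Suppose that every finite subfamily can be
split into two parts so that each point lying in at least $h$ of its members is
covered by both parts. Let $\R\subseteq\F$ be such that each point lies in
finitely many members of $\R$. Then, for every $k\geq3$, $\R$ can be split into
$k$ parts so that each point lying in at least $k^{a\log\log k}$ members of $\R$
is covered by all $k$ parts. Here $a$ depends only on $h$.
\end{corollary}

Two common additional properties give a polynomial bound. A hypergraph is
\emph{shrinkable} if every hyperedge of size $t\geq2$ contains a hyperedge of
size $t-1$. This property passes to induced sub-hypergraphs. It holds, for
instance, for points in general position with respect to octants or to homothets
of a convex polygon.

\begin{theorem}
\label{th:poly}
Let $h,k\geq2$, and let $H$ be a hypergraph with $m_H(2)\leq h$.
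\begin{enumerate}
\item[(i)] If $H$ is shrinkable, then $m_H(k)\leq k^{a}$, where $a$ depends only
on $h$.
\item[(ii)] If $L$ is a positive integer such that $c_{H[S]}(t)\leq Lt$ for all
$S$ and $t$, then $m_H(k)\leq(4Lh)^{\lceil\log k\rceil}$. In particular, this
applies when $H$ is induced by regions of linear union-complexity.
\end{enumerate}
\end{theorem}

The stronger conjecture that $m_H(k)$ is linear in $k$ whenever $m_H(2)$ is
bounded remains open.

Our method also works when the initial colorings use more than two colors.
Suppose that $\chi(H[S])\leq q$ for all $S$. Repeatedly coloring the color
classes gives $c_H(k)\leq q^{k-1}$. We reduce this to a polynomial. Thus the
hypothesis of (\ref{eq:HKS}) for $k=2$ implies it for every $k$, with
$\ell=k^{O(1)}$.

\begin{theorem}
\label{th:colorful}
For every $q\geq2$ there is a constant $a$ with the following property. Let $H$
be a hypergraph with $n\geq2$ vertices such that $\chi(H[S])\leq q$ for all $S$.
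Then $c_H(k)\leq k^a$ and $f_H(k-1)=O(k^a\log n)$ for all $k\geq2$.
\end{theorem}

The next definition covers the hypotheses of all three theorems.

\begin{definition}
Let $q,h\geq2$ be integers. A hypergraph $H=(V,\E)$ is
\emph{$(q,h)$-splittable} if for every $S\subseteq V$ there is a coloring
$\chi_S:S\to[q]$ under which no hyperedge of $H[S]$ with at least $h$ vertices
is monochromatic.
\end{definition}

We fix one such coloring $\chi_S$ for each $S$. Induced sub-hypergraphs of a
$(q,h)$-splittable hypergraph are again $(q,h)$-splittable.

The difficulty is that $\chi_S$ may separate just one vertex from the rest of a
huge hyperedge, and one vertex cannot be split further. The following theorem
overcomes this.

\begin{theorem}
\label{th:parts}
For all $q,h\geq2$ there is a positive integer $C$ with the following property.
For every $(q,h)$-splittable hypergraph $H=(V,\E)$ and every integer $x\geq2$,
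there is a partition of $V$ such that each hyperedge with at least $Cx\log x$
vertices has at least $x$ vertices in each of two different parts. If $H$ is
shrinkable, then $Cx\log x$ can be replaced by $Cx$.
\end{theorem}

The geometric bounds of \cite{aloupis,HKS} come from a sparse Delaunay-type
graph. We show that every splittable hypergraph carries a fractional substitute
for such a graph.

\begin{definition}
A \emph{weighting} of $V$ is a function $w:V\times V\to[0,\infty)$ such that
$w(v,v)=0$ and $\sum_{u\in V}w(v,u)\leq1$ for every $v\in V$. For
$A\subseteq V$, put $w(A)=\sum_{u,v\in A}w(v,u)$.
\end{definition}

A weighting of a subset of $V$ is regarded as a weighting of $V$ by extending it
with zeros.

\begin{theorem}
\label{th:weights}
For all $q,h\geq2$ there are an integer $s\geq2$ and a real $0<\eps<1$ such that
every $(q,h)$-splittable hypergraph has a weighting $w$ with $w(e)\geq\eps$ for
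every hyperedge $e$ of size exactly $s$.
\end{theorem}

For discrete intervals, each vertex can put its whole weight on its left
neighbor. The content of Theorem~\ref{th:weights} is that one unit of weight per
vertex always suffices, however many hyperedges pass through that vertex.

Several steps below adapt known ideas. Doubling the number of colors follows the
recursive approach of \cite{CKMU,KPself}. Lemma~\ref{lem:order} is an instance
of Edmonds' greedy principle for polymatroids \cite{Edmonds}.
Lemma~\ref{lem:sample} uses the sampling technique of Clarkson and Shor
\cite{CS}, and Lemma~\ref{lem:round} is a weighted form of the degeneracy
argument in \cite{aloupis,HKS}. The statement of Theorem~\ref{th:weights} was
suggested by the container method \cite{BMS,ST}, although its proof uses no
container theorem.\\

\noindent
\textbf{Organization.} Section~\ref{sec:framework} derives
Theorems~\ref{th:main} and~\ref{th:poly} and Corollary~\ref{cor:cover} from
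Theorem~\ref{th:parts}. Theorem~\ref{th:weights} is proved in
Section~\ref{sec:weights}. It is used in Section~\ref{sec:colorings} to prove
Theorems~\ref{th:parts} and~\ref{th:colorful}.

\section{A Framework For Polychromatic Coloring}
\label{sec:framework}

Here we assume Theorem~\ref{th:parts} and use it to double the number of colors
in a polychromatic coloring. Let $C$ be its constant for the pair $(2,h)$. Put
$g(x)=\lceil Cx\log x\rceil$ in general, and $g(x)=Cx$ in the shrinkable case.
Let $g^{(i)}$ be the $i$th iterate of $g$, with $g^{(0)}(x)=x$, and let
$j=\lceil\log h\rceil$.\\

\noindent
\textbf{Framework $\mathcal{D}$:}\\
\textbf{Input:} A $(2,h)$-splittable hypergraph $H=(V,\E)$, and integers $k$ and
$x\geq\max\{2,m_H(k)\}$.\\
\textbf{Output:} A $2k$-coloring in which all hyperedges of size at least
$g^{(j)}(x)$ contain all colors.
\begin{algorithmic}[1]
\STATE $\A\leftarrow\{V\}$.
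\FOR{$i=j-1,j-2,\ldots,0$}
\STATE \textbf{Partition:} Replace each $U\in\A$ by the parts that
Theorem~\ref{th:parts} gives for $H[U]$ and the parameter $g^{(i)}(x)$.
\ENDFOR
\STATE \textbf{Color:} Color each $U\in\A$ with the palette $[k]$ so that every
hyperedge of $H[U]$ of size at least $x$ contains all $k$ colors. Let
$V_1,\ldots,V_k$ be the resulting color classes of $V$.
\STATE \textbf{Split:} For each $t\in[k]$, give every $v\in V_t$ the color
$(t,\chi_{V_t}(v))$.
\end{algorithmic}
\ \\
\noindent
\textbf{Proof of Theorems~\ref{th:main} and~\ref{th:poly}(i).}
We first verify the output. Let $|e|\geq g^{(j)}(x)$. By induction, after the
iteration with index $i$ there are at least $2^{j-i}$ parts that each contain at
least $g^{(i)}(x)$ vertices of $e$. So when the loop ends, at least $h$ parts
contain at least $x$ vertices of $e$ each. The Color step is possible because
$x\geq m_H(k)$. In that step, each of these parts supplies $e$ with a vertex of
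every color. Hence $|e\cap V_t|\geq h$ for all $t$, and $e$ contains both
colors $(t,1)$ and $(t,2)$.

The framework applies equally to every induced sub-hypergraph, so
$m_H(2k)\leq g^{(j)}(x)$. Starting from $m_H(2)\leq h$, we obtain
\begin{equation}
\label{eq:iterate}
m_H(2^i)\leq g^{(j(i-1))}(h)\qquad\mbox{for all } i\geq1 .
\end{equation}
Take $i=\lceil\log k\rceil$. In the shrinkable case the right-hand side is
$hC^{j(i-1)}=k^{O(1)}$.

In the general case put $y_t=\log g^{(t)}(h)$. Then $y_t\geq1$ and
$y_{t+1}\leq y_t+\log y_t+\log(2C)$. In particular
$y_{t+1}\leq y_t+O(\sqrt{y_t})$, so $y_t=O(t^2)$ for $t\geq1$. Substituting this
back gives $y_{t+1}-y_t=O(\log(t+2))$, and hence $y_t=O(t\log(t+2))$. With
$t=j(i-1)=O(\log k)$, we conclude that $\log m_H(k)=O(\log k\log\log k)$. All
constants depend only on $h$. \qed

\medskip\noindent
\textbf{Proof of Corollary~\ref{cor:cover}.}
Each point lying in at least $k^{a\log\log k}$ members of $\R$ imposes a
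condition on the colors of finitely many members. Any finite set of these
conditions involves a finite subfamily $\R'$. Since $m_{H(\R')}(2)\leq h$, these
conditions can be satisfied together by Theorem~\ref{th:main}. Compactness of
$[k]^{\R}$ gives a coloring that satisfies all the conditions. \qed

\medskip\noindent
\textbf{Proof of Theorem~\ref{th:poly}(ii).}
As $m_H(1)=1$, it suffices to show that $m_H(2k)\leq4Lh\cdot m_H(k)$ for all
$k\geq1$. Put $x=m_H(k)$ and $t=4Lhx$. Given $S\subseteq V$, take a $t$-colorful
coloring of $H[S]$ with $Lt$ colors. Arrange the colors in $t/(2h)$ groups of
$2Lh$ colors each. This partitions $S$ into at most $t/(2h)$ parts.

A hyperedge $e$ of $H[S]$ with $|e|\geq t$ has $t$ vertices of distinct colors.
The parts containing fewer than $h$ of these vertices account for at most $t/2$
of them, and no part contains more than $2Lh$ of them. So at least $t/(4Lh)=x$
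parts contain at least $h$ vertices of $e$. Color each part $U$ by $\chi_U$.
Then $e$ has at least $x$ vertices in each of the two color classes. Finally,
color the two classes polychromatically with disjoint palettes of $k$ colors.
\qed

\section{Weightings of Splittable Hypergraphs}
\label{sec:weights}

This section is devoted to Theorem~\ref{th:weights}. We color a random subset of
the vertices and reveal the outcome one vertex at a time. The weight $w(v,u)$
measures how much the outcome at $u$ changes our prediction of the colors that
will be available at $v$. If a hyperedge had very little weight, we could steer
the process at its vertices and make it monochromatic.

Fix a $(q,h)$-splittable hypergraph $H=(V,\E)$ with $V\neq\emptyset$, and put
$$
s=64q^5h,\qquad p=\frac{1}{8s^2},\qquad \delta=\frac{p}{2q},\qquad
\eps=\frac{\delta^s}{2qs^4}.
$$
Let $S$ contain each vertex independently with probability $p$. Define
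$X_v=\chi_S(v)$ for $v\in S$, and $X_v=0$ for $v\notin S$. For a linear order
$\sigma$ on $V$, let $X_{<v}$ be the sequence of values at the vertices that
precede $v$. Let $X_{\leq v}$ include the value at $v$ as well.

We shall choose $\sigma$ at random, independently of $S$. For $v\in V$ and
$i\in[q]$, consider the random variables
$$
a_{v,i}=\Prob[X_v=i\mid\sigma,X_{<v}],\qquad a_v=\sum_{i\in[q]}a_{v,i}.
$$
Note that $\Ex[a_v]=p$. The colors of earlier vertices may reveal whether $v$
belongs to $S$, so $a_v$ could be zero most of the time. A suitable distribution
of $\sigma$ prevents this for all vertices at once.

\begin{lemma}
\label{lem:order}
There is a distribution of $\sigma$ such that
$\Prob[a_v\geq p/2]\geq 1/(64q^4)$ for every $v\in V$.
\end{lemma}

\begin{proof}
Let $\Ent$ denote Shannon entropy with natural logarithms, and let $Y_v$ be the
indicator of $v\in S$. For a fixed order $\sigma$, put
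$$
I_v^\sigma=\Ent(Y_v)-\Ent(Y_v\mid X_{<v}).
$$
The variable $X_v$ determines $Y_v$, and $\Ent(X_v\mid Y_v)\leq p\ln q$. Hence
$\Ent(X_v\mid X_{<v})\leq\Ent(Y_v\mid X_{<v})+p\ln q$. Let $U$ be an initial
segment of $\sigma$. The independence of the $Y_v$ and the chain rule give
$$
\sum_{v\in U}\Ent(Y_v)\leq\Ent\big((X_v)_{v\in U}\big)
\leq\sum_{v\in U}\Ent(Y_v\mid X_{<v})+|U|\,p\ln q .
$$
That is, $\sum_{v\in U}I_v^\sigma\leq|U|\,p\ln q$.

Let $\lambda$ be any probability vector on $V$, and let $\sigma$ list the
vertices in non-increasing order of $\lambda_v$. Then $\lambda$ is a
non-negative combination of indicator vectors of initial segments, so
$\sum_v\lambda_vI_v^\sigma\leq p\ln q$. By the minimax theorem for the finite
matrix $(I_v^\sigma)$, there is a distribution of $\sigma$ such that
$\Ex_\sigma[I_v^\sigma]\leq p\ln q$ for every $v$. We use this distribution.

Fix $v$ and put $Z=a_v/p$, so that $\Ex[Z]=1$. The usual formula for mutual
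information gives
$$
\Ex_\sigma[I_v^\sigma]=
\Ex\Big[a_v\ln\frac{a_v}{p}+(1-a_v)\ln\frac{1-a_v}{1-p}\Big].
$$
The second summand is at least $p-a_v$, which has mean zero. Therefore
$\Ex[Z\ln Z]\leq\ln q$. Since $z\ln z\geq-\ln2$ for all $z\geq0$, we get
$\Ex[Z\ln Z\cdot\mathbf{1}_{Z>1}]\leq\ln(2q)$. So the values $Z>(2q)^4$
contribute at most $1/4$ to $\Ex[Z]$. The values $Z<1/2$ contribute at most
$1/2$. The remaining values must contribute at least $1/4$, and thus
$(2q)^4\,\Prob[Z\geq1/2]\geq1/4$. \qed
\end{proof}

\noindent
\textbf{Proof of Theorem~\ref{th:weights}.}
Choose $\sigma$ as in Lemma~\ref{lem:order}. Say that a color $i$ is
\emph{available} at $v$ if $a_{v,i}\geq\delta$, and that $v$ is \emph{blocked}
if $a_v>1/2$. Define
$$
F_{v,i}=\mathbf{1}[\,i\mbox{ is available at }v\,]
-s\cdot\mathbf{1}[\,v\mbox{ is blocked}\,].
$$
Then $|F_{v,i}|\leq s$, and $F_{v,i}$ is determined by $\sigma$ and $X_{<v}$.

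\smallskip\noindent\emph{The weighting.}
For a function $F$ of $(\sigma,X)$ and a vertex $u$, put
$$
\Delta_uF=\Ex[F\mid\sigma,X_{\leq u}]-\Ex[F\mid\sigma,X_{<u}].
$$
Given $\sigma$, these are the differences of a martingale, and so they are
orthogonal. Consequently,
\begin{equation}
\label{eq:mart}
F=\Ex[F\mid\sigma]+\sum_{u\in V}\Delta_uF
\qquad\mbox{and}\qquad
\sum_{u\in V}\Ex\big[(\Delta_uF)^2\big]\leq\Ex[F^2].
\end{equation}
Define
$$
w(v,u)=\frac{1}{qs^2}\sum_{i\in[q]}\Ex\big[(\Delta_uF_{v,i})^2\big].
$$
By (\ref{eq:mart}) we have $\sum_uw(v,u)\leq1$. Also $w(v,v)=0$, because
$\Delta_vF_{v,i}=0$. So $w$ is a weighting.

\smallskip\noindent\emph{Choosing a color.}
Let $e$ be a hyperedge of size $s$. If $a_v\geq p/2$, then some color is
available at $v$. By Lemma~\ref{lem:order}, the expected number of pairs $(v,i)$
with $v\in e$ and $i$ available at $v$ is at least $s/(64q^4)=qh$. Fix a color
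$i$ that contributes at least $h$ to this expectation. By Markov's inequality,
each vertex is blocked with probability at most $2p$. Hence
\begin{equation}
\label{eq:before}
\sum_{v\in e}\Ex[F_{v,i}]\geq h-2ps^2=h-\frac14 .
\end{equation}

\smallskip\noindent\emph{Steering the process.}
We define a second distribution $\Prob^*$ of $(\sigma,X)$, with expectation
$\Ex^*$. The quantities $a_{v,i}$, $F_{v,i}$ and $\Delta_uF_{v,i}$ remain the
functions of $(\sigma,X)$ defined above. Draw $\sigma$ as before, and generate
the values $X_u$ in the order $\sigma$ by the following rules.
\begin{itemize}
\item If $u\notin e$, or if $u$ is blocked, draw $X_u$ from its original
conditional distribution given $\sigma$ and $X_{<u}$.
\item If $u\in e$ is not blocked, set $X_u=i$ when $i$ is available at $u$, and
set $X_u=0$ otherwise.
\end{itemize}
A value prescribed by the second rule has original conditional probability at
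least $\min\{\delta,1/2\}=\delta$. So every history that we generate has
positive original probability, and the process is well defined. The second rule
is used at most $s$ times. Thus every outcome $\omega$ satisfies
\begin{equation}
\label{eq:density}
\Prob^*[\omega]\leq\delta^{-s}\,\Prob[\omega].
\end{equation}
In particular, under $\Prob^*$ the non-zero values of $X$ still form the
coloring $\chi_S$ of the set $S=\{v:X_v\neq0\}$.

We claim that, with $\Prob^*$-probability one,
\begin{equation}
\label{eq:after}
\sum_{v\in e}F_{v,i}\leq h-1 .
\end{equation}
If some vertex of $e$ is blocked, the sum is at most $s-s=0$. Otherwise
$e\cap S$ consists exactly of the vertices of $e$ at which $i$ is available, and
they all have color $i$. The sum then equals $|e\cap S|$. This is less than $h$,
since $e\cap S$ is monochromatic under $\chi_S$.

\smallskip\noindent\emph{Comparing the two distributions.}
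Apply $\Ex^*$ to the identity in (\ref{eq:mart}) with $F=F_{v,i}$. The order
$\sigma$ has the same distribution in both processes, so the first term
contributes $\Ex[F_{v,i}]$. For $u\notin e$, the conditional distribution of
$X_u$ given $\sigma$ and $X_{<u}$ is unchanged, so $\Ex^*[\Delta_uF_{v,i}]=0$.
Therefore
$$
\Ex^*[F_{v,i}]-\Ex[F_{v,i}]=\sum_{u\in e}\Ex^*[\Delta_uF_{v,i}].
$$
By the Cauchy--Schwarz inequality and (\ref{eq:density}),
$$
\big|\Ex^*[\Delta_uF_{v,i}]\big|
\leq\sqrt{\Ex^*\big[(\Delta_uF_{v,i})^2\big]}
\leq\sqrt{\delta^{-s}qs^2\,w(v,u)} .
$$
Now sum over $v\in e$, and use (\ref{eq:before}), (\ref{eq:after}) and the
Cauchy--Schwarz inequality once more:
$$
\frac34\leq\sqrt{\delta^{-s}qs^2}\sum_{u,v\in e}\sqrt{w(v,u)}
\leq\sqrt{\delta^{-s}qs^4\,w(e)} .
$$
This gives $w(e)\geq\eps$. \qed

\section{From Weightings to Colorings}
\label{sec:colorings}

Throughout this section $H=(V,\E)$ is $(q,h)$-splittable, and $s$ and $\eps$ are
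as in Theorem~\ref{th:weights}. Implied constants depend only on $q$ and $h$.

\subsection{Partitions with Two Large Parts}
\label{sec:parts}

The proof of Theorem~\ref{th:parts} has three steps. We first transfer
Theorem~\ref{th:weights} to larger hyperedges. We then turn weightings into
colorings. Finally, we deal with hyperedges of all sizes simultaneously. Put
$$
c=\eps\,(16hs)^{-s},\qquad K=\lceil 3/c\rceil .
$$

\begin{definition}
A set $B\subseteq V$ is \emph{tight} for a weighting $W$ if
$$
W(A)\geq c\,\frac{|A|^s}{|B|^{s-1}}
\qquad\mbox{for every }A\subseteq B\mbox{ with }|A|\geq s .
$$
\end{definition}

Sets with fewer than $s$ elements are tight for every weighting.

Let $\A$ be a partition of $V$, and let $d(e)$ be the number of parts that meet
a hyperedge $e$. Such a part is \emph{heavy} for $e$ if it contains at least $h$
vertices of $e$, and \emph{light} otherwise. A \emph{core} of $e$ is a set
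$B\subseteq e$ with $|B|\geq d(e)/2$ whose vertices lie in distinct light parts.
If $\A$ is the partition into singletons, then every hyperedge is a core of
itself.

\begin{lemma}
\label{lem:sample}
For every partition $\A$ and every integer $D\geq2$, there is a weighting $W$
for which all cores of all hyperedges $e$ with $D/2<d(e)\leq D$ are tight.
\end{lemma}

\begin{proof}
Select each part of $\A$ with probability $1/D$. Then put each vertex of a
selected part into a set $S$ with probability $1/h$. All choices are
independent. Let $w_S$ be the weighting that Theorem~\ref{th:weights} gives for
$H[S]$, and put $W=D\cdot\Ex[w_S]$. This is a weighting, since
$\sum_uW(v,u)\leq D\cdot\Prob[v\in S]\leq1$.

Let $B$ be a core of a hyperedge $e$ with $D/2<d(e)\leq D$. Let $A\subseteq B$
with $|A|\geq s$, and let $T$ be an $s$-element subset of $A$. We use the
inequality $(1-1/t)^t\geq1/4$ for $t\geq2$. With probability at least
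$D^{-s}/4$, the selected parts that meet $e$ are exactly the $s$ parts that meet
$T$. Each of these parts is light. So, once selected, it contributes its vertex
of $T$ and no other vertex of $e$ with probability at least $1/(4h)$. Hence
$$
\Prob[e\cap S=T]\geq\tfrac14(4hD)^{-s}.
$$
On this event, $T$ is a hyperedge of $H[S]$ of size $s$, and so
$w_S(A)\geq w_S(T)\geq\eps$. The events for different sets $T$ are disjoint.
Using $\binom{|A|}{s}\geq(|A|/s)^s$ and $D<2d(e)\leq4|B|$, we get
$$
W(A)\geq\frac{D\eps}{4}\binom{|A|}{s}(4hD)^{-s}
\geq\frac{\eps}{4(4hs)^s}\cdot\frac{|A|^s}{(4|B|)^{s-1}}
=c\,\frac{|A|^s}{|B|^{s-1}},
$$
as required. \qed
\end{proof}

\begin{lemma}
\label{lem:round}
Let $L,Q\geq1$ be integers, and let $W_1,\ldots,W_L$ be weightings of $V$. There
is a coloring of $V$ with $KLQ^{s-1}$ colors such that every set $B$ that is
tight for some $W_j$ has fewer than $\max\{s,|B|/Q\}$ vertices of each color.
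\end{lemma}

\begin{proof}
Give each unordered pair $\{u,v\}$ the weight $\sum_j(W_j(u,v)+W_j(v,u))$. The
pairs inside a non-empty set $U$ have total weight at most $L|U|$. So some
vertex of $U$ has total weight at most $2L$ to the rest of $U$. Remove such
vertices one after another, starting with $U=V$, and reverse the order of
removal. In the resulting order, each vertex has total weight at most $2L$ to
its predecessors.

Put $N=KLQ^{s-1}$ and color the vertices in this order. For each vertex choose a
color such that its total weight to the predecessors of that color is at most
$2L/N$. Then every non-empty monochromatic set $A$ satisfies, for every $j$,
$$
W_j(A)\leq\frac{2L|A|}{N}<\frac{c|A|}{Q^{s-1}} .
$$
On the other hand, if $B$ is tight for $W_j$ and $A\subseteq B$ has at least
$\max\{s,|B|/Q\}$ elements, then $W_j(A)\geq c|A|/Q^{s-1}$. So such a set $A$ is
not monochromatic. \qed
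\end{proof}

Applied to the partition into singletons, these lemmas need a separate weighting
for each dyadic range of hyperedge sizes. The number of ranges is unbounded. We
avoid this by counting parts instead of vertices.

A \emph{splitting round} replaces each part $U$ of a partition by the color
classes of $\chi_U$. A hyperedge is \emph{$r$-mixed} under a coloring if it has
at least $r$ vertices outside each color class. This property is preserved when
the coloring is refined.

\begin{lemma}
\label{lem:simple}
Let $r$ be a positive integer.
\begin{enumerate}
\item[(a)] There is a partition of $V$ into at most $q^r$ parts such that every
hyperedge with at least $hr$ vertices meets at least $r$ parts.
\item[(b)] For every partition of $V$, there is a $q$-coloring under which all
hyperedges with at least $r$ heavy parts are $r$-mixed.
\item[(c)] If $\rho>0$ and $e$ is $\rho$-mixed under an $N$-coloring, then two
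color classes contain at least $\rho/N$ vertices of $e$ each.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), start with $\{V\}$ and perform $r$ splitting rounds. As long as a
hyperedge with at least $hr$ vertices meets fewer than $r$ parts, it has a heavy
part. The next round then increases the number of parts that it meets.

For (b), color each part $U$ by $\chi_U$. For every color, each heavy part
contains a vertex of the hyperedge that has a different color.

For (c), take the two classes with the most vertices of $e$. At least $\rho$
vertices of $e$ lie outside the first, so the second contains at least $\rho/N$.
\qed
\end{proof}

\begin{lemma}
\label{lem:dichotomy}
For every integer $r\geq2$, there are a coloring of $V$ with $q^2$ colors and a
list of $O(\log r)$ weightings with the following property. Every hyperedge with
at least $2hr$ vertices either is $r$-mixed, or contains a set of at least $r$
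vertices that is tight for a weighting in the list.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:simple}(a), there is a partition $\A$ such that
$2r\leq d(e)\leq q^{2r}$ whenever $|e|\geq2hr$. Let $\varphi_1$ be the coloring
that Lemma~\ref{lem:simple}(b) gives for $\A$. For $j\geq1$, let $W_j$ be the
weighting that Lemma~\ref{lem:sample} gives for $\A$ and $D=2^j$.

Apply Lemma~\ref{lem:round} to $W_1,\ldots,W_{2qr}$ with $Q=2r$. The color
classes form a second partition $\A'$ with at most $N=Kq(2r)^s$ parts. Let
$\varphi_2$ be the coloring that Lemma~\ref{lem:simple}(b) gives for $\A'$. Put
$R=2shN$. Our coloring is $(\varphi_1,\varphi_2)$, and our list consists of the
$W_j$ with $j\leq\lceil\log(2R)\rceil$. The list has length $O(\log r)$.

Let $|e|\geq2hr$. If at least half of the parts of $\A$ that meet $e$ are heavy,
then $e$ is $r$-mixed under $\varphi_1$. Otherwise $e$ has a core $B$, and
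$|B|\geq d(e)/2\geq r$. This core is tight for $W_j$, where
$j=\lceil\log d(e)\rceil\leq2qr$. There are two cases.

If $|B|<R$, then $d(e)<2R$. So $W_j$ is in the list, and $B$ is the required
tight set.

If $|B|\geq R$, then $|B|/(2r)\geq s$. So each part of $\A'$ contains fewer than
$|B|/(2r)$ vertices of $B$. The parts with fewer than $h$ vertices of $B$
together contain at most $hN\leq|B|/2$ of them. Hence at least $r$ parts of
$\A'$ are heavy for $e$, and $e$ is $r$-mixed under $\varphi_2$. \qed
\end{proof}

\noindent
\textbf{Proof of Theorem~\ref{th:parts}.}
Let $r\geq2s$, and take the coloring and the list from
Lemma~\ref{lem:dichotomy}. Apply Lemma~\ref{lem:round} to the list with $Q=2$.
This gives a second coloring, with $O(\log r)$ colors. Under it, a set $B$ with
$|B|\geq r$ that is tight for a listed weighting has fewer than $|B|/2$ vertices
of each color. So a hyperedge containing such a set is $(r/2)$-mixed.

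The product of the two colorings has at most $C_1\log r$ colors, where
$C_1=O(1)$. Under it, every hyperedge with at least $2hr$ vertices is
$(r/2)$-mixed. By Lemma~\ref{lem:simple}(c), every such hyperedge has at least
$r/(2C_1\log r)$ vertices in each of two classes.

Now take $r=\lceil C_2x\log x\rceil$ with a constant $C_2\geq2s$. Since
$x\geq2$, we have $\log r\leq(3+\log C_2)\log x$. Thus $r/(2C_1\log r)\geq x$
provided that $C_2\geq2C_1(3+\log C_2)$, which holds for a sufficiently large
$C_2$. As $2hr=O(x\log x)$, the first assertion follows.

Suppose next that $H$ is shrinkable. Put $N=K2^{s-1}$ and $m=2sNx$. Apply
Lemma~\ref{lem:sample} to the partition into singletons with $D=m$. We get one
weighting for which all hyperedges of size $m$ are tight. By
Lemma~\ref{lem:round} with $Q=2$, there is an $N$-coloring under which they are
all $(m/2)$-mixed. Each of them therefore has at least $m/(2N)\geq x$ vertices
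in each of two classes. Every larger hyperedge contains a hyperedge of size $m$,
and $m=O(x)$. \qed

\medskip\noindent
\textbf{Remark.} The constants are effective. For $q=2$ we have $s=O(h)$, and
each of $1/\eps$, $K$ and $C$ is $2^{O(h\log h)}$. By (\ref{eq:iterate}),
$m_H(2)\leq h$ implies $m_H(3)\leq m_H(4)\leq2^{O(h\log^2h)}$. The weightings
are defined through all the colorings $\chi_S$, so we make no claim about
running time.

\subsection{Colorful and Strong Conflict-Free Colorings}
\label{sec:colorful}

It remains to prove Theorem~\ref{th:colorful}. We apply
Lemma~\ref{lem:dichotomy} recursively, collect the weightings from all levels,
and use Lemma~\ref{lem:round} only once.

\medskip\noindent
\textbf{Proof of Theorem~\ref{th:colorful}.}
The hypergraph is $(q,2)$-splittable, so we take $h=2$. Put
$J=\lceil\log k\rceil$ and
$$
r_j=sk\,(4q^2)^{J-j}\quad(0\leq j\leq J),\qquad M=4r_0=k^{O(1)} .
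$$
Let $\A_0=\{V\}$. For $0\leq j<J$, apply Lemma~\ref{lem:dichotomy} with $r=r_j$
to $H[U]$ for each $U\in\A_j$. Let $\A_{j+1}$ be obtained by replacing each $U$
with its color classes. Then $\A_J$ has at most $q^{2J}=k^{O(1)}$ parts.

Collect all the weightings from these applications in one list. Add the
weightings that Lemma~\ref{lem:sample} gives for the partition into singletons
and $D=2,4,\ldots,2^{\lceil\log M\rceil}$. The list has $k^{O(1)}$ members, and
every hyperedge with fewer than $M$ vertices is tight for one of them. Apply
Lemma~\ref{lem:round} to this list with $Q=M$, and let $\psi$ be the resulting
coloring. It has $k^{O(1)}$ colors.

Take the common refinement of $\A_J$ and the classes of $\psi$, and perform $s$
splitting rounds on it. Give each part its own color. This uses $k^{O(1)}$
colors. We show that the coloring is $k$-colorful.

Suppose that $|e|<M$. Since $e$ is tight, it has fewer than $s$ vertices in each
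class of $\psi$. As $h=2$, each splitting round decreases the largest number of
vertices of $e$ in one part, as long as this number exceeds one. So all vertices
of $e$ end up with distinct colors.

Suppose that $|e|\geq M$. If $e$ contains a set $B$ with $|B|\geq sk$ that is
tight for a listed weighting, then each class of $\psi$ contains fewer than
$\max\{s,|B|/M\}\leq|B|/k$ vertices of $B$. So $e$ receives at least $k$ colors.

If $e$ contains no such set, consider any $j<J$ and any $U\in\A_j$ with
$|e\cap U|\geq4r_j$. The first alternative of Lemma~\ref{lem:dichotomy} must
hold for $e\cap U$. By Lemma~\ref{lem:simple}(c), two parts of $\A_{j+1}$ inside
$U$ contain at least $r_j/q^2=4r_{j+1}$ vertices of $e$ each. Starting from
$|e|\geq4r_0$, we see that $e$ meets at least $2^J\geq k$ parts of $\A_J$. Again
$e$ receives at least $k$ colors.

Thus $c_H(k)\leq k^a$ for a constant $a$ depending only on $q$. The same bound
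holds for every induced sub-hypergraph, so (\ref{eq:HKS}) gives
$f_H(k-1)=O(k^a\log n)$. \qed

\begin{thebibliography}{99}

\bibitem{aloupis2}
G.~Aloupis, J.~Cardinal, S.~Collette, S.~Langerman, D.~Orden, and P.~Ramos.
Decomposition of multiple coverings into more parts.
\emph{Discrete Comput. Geom.}, 44, 2010.

\bibitem{aloupis}
G.~Aloupis, J.~Cardinal, S.~Collette, S.~Langerman, and S.~Smorodinsky.
Coloring geometric range spaces.
\emph{Discrete Comput. Geom.}, 41, 2009.

\bibitem{BMS}
J.~Balogh, R.~Morris, and W.~Samotij.
Independent sets in hypergraphs.
\emph{J. Amer. Math. Soc.}, 28, 2015.

\bibitem{Berge}
C.~Berge.
Balanced matrices.
\emph{Math. Programming}, 2, 1972.

\bibitem{CKMU}
J.~Cardinal, K.~Knauer, P.~Micek, and T.~Ueckerdt.
Making octants colorful and related covering decomposition problems.
\emph{SIAM J. Discrete Math.}, 28, 2014.

\bibitem{CS}
K.~L. Clarkson and P.~W. Shor.
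Applications of random sampling in computational geometry, II.
\emph{Discrete Comput. Geom.}, 4, 1989.

\bibitem{Edmonds}
J.~Edmonds.
Submodular functions, matroids, and certain polyhedra.
In \emph{Combinatorial Structures and Their Applications}. Gordon and Breach,
1970.

\bibitem{GV}
M.~Gibson and K.~Varadarajan.
Optimally decomposing coverings with translates of a convex polygon.
\emph{Discrete Comput. Geom.}, 46, 2011.

\bibitem{HKS}
E.~Horev, R.~Krakovski, and S.~Smorodinsky.
Conflict-free coloring made stronger.
In \emph{Proc. SWAT}, 2010. arXiv:1006.2926.

\bibitem{KPoct}
B.~Keszegh and D.~P\'alv\"olgyi.
Octants are cover-decomposable.
\emph{Discrete Comput. Geom.}, 47, 2012.

\bibitem{KPself}
B.~Keszegh and D.~P\'alv\"olgyi.
Convex polygons are self-coverable.
\emph{Discrete Comput. Geom.}, 51, 2014.

\bibitem{Pach80}
J.~Pach.
Decomposition of multiple packing and covering.
In \emph{2. Kolloquium \"uber Diskrete Geometrie}, Salzburg, 1980.

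\bibitem{Pach86}
J.~Pach.
Covering the plane with convex polygons.
\emph{Discrete Comput. Geom.}, 1, 1986.

\bibitem{PPT}
J.~Pach, D.~P\'alv\"olgyi, and G.~T\'oth.
Survey on decomposition of multiple coverings.
In \emph{Geometry: Intuitive, Discrete, and Convex}. Springer, 2013.

\bibitem{PachToth}
J.~Pach and G.~T\'oth.
Decomposition of multiple coverings into many parts.
\emph{Comput. Geom.}, 42, 2009.

\bibitem{Pal}
D.~P\'alv\"olgyi.
Note on polychromatic coloring of hereditary hypergraph families.
\emph{Graphs Combin.}, 40, 2024.

\bibitem{ST}
D.~Saxton and A.~Thomason.
Hypergraph containers.
\emph{Invent. Math.}, 201, 2015.

\end{thebibliography}

\end{document}
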